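# Tight Bounds for Approximate Coloring on Treewidth and Clique-Width

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how much time approximation can save for $k$-Coloring parameterized by treewidth. For every real $r\ge1$, splitting the graph into $\lfloor r\rfloor$ parts gives an $r$-approximation in time $O^*(k^{\mathrm{tw}/\lfloor r\rfloor})$. We prove that this exponent is optimal for every $r$. An $r$-approximation running in time $f(k)\,k^{(1/\lfloor r\rfloor-\epsilon)\mathrm{tw}}|G|^{O(1)}$ would decide the satisfiability of CNF formulas of unbounded width, and even of arbitrary Boolean formulas, in time $(2-\epsilon')^n|\phi|^{O(1)}$. If no such algorithm exists, ratio $1.99$ has the same exponent as exact coloring, and the exponent halves at ratio $2$.

The same reduction shows that, unless $\mathrm{FPT}=\mathrm{W}[1]$, no constant-factor approximation runs in time $O^*(2^{o(\mathrm{tw}\log\mathrm{tw})})$ or $O^*(2^{o(k)\cdot\mathrm{cw}})$. Both bounds are matched by exact algorithms. The proofs do not use the PCP theorem.

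## 1 Introduction

The exact complexity of Coloring on graphs of small width is well understood. Dynamic programming solves $k$-Coloring in time $O^*(k^{\mathrm{tw}})$, and so computes the chromatic number in time $O^*(2^{O(\mathrm{tw}\log \mathrm{tw})})$. Lokshtanov, Marx, and Saurabh proved matching lower bounds [17, 18]. For clique-width, Lampis [14] showed that the right running time is $O^*((2^k-2)^{\mathrm{cw}})$. These lower bounds were first based on the ETH and the SETH, whose refutation was announced in 2026 (see [19]). They also follow from hypotheses that remain open [15, 16, 20].

Much less is known when extra colors are allowed. Lampis [14] closed his paper by asking how robust these bounds are under approximation, and noted that faster algorithms had not been excluded even for a small additive error.

The two standard routes to a lower bound do not answer this question. The first is the NP-hardness of approximate coloring [12], which now extends to coloring 3-colorable graphs with any constant number of colors [10, 21]. Such reductions control the treewidth only through the number of vertices. Since the chromatic number can be computed in time $O^*(2^{|V|})$ [3], this cannot give a base larger than $2$. The second route is the one used for exact coloring, where the hard instances can be taken to be one large hub with small components attached [9]. These instances have a $2$-approximation in time single-exponential in the size of the hub: use one set of colors for the hub and another for the components.

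**Contribution.** Our main result (Theorem 4) is that the optimal running time of an $r$-approximation for $k$-Coloring is
$$O^*\big(k^{(1/\lfloor r\rfloor\pm o(1))\,\mathrm{tw}}\big)$$
for every real $r\ge1$, where the $o(1)$ term vanishes as $k$ grows. The lower bound assumes that formula satisfiability cannot be solved exponentially faster than by exhaustive search. The upper bound (Theorem 13) is an easy consequence of a known partition result [5]. The trade-off between time and approximation is therefore a staircase. Going from $k$ to $1.99k$ colors does not improve the exponent, and neither does going from $2k$ to $2.99k$.

We then apply the reduction under a weaker hypothesis, which follows from $\mathrm{FPT}\ne\mathrm{W}[1]$ (Theorem 12). No constant-factor approximation of the chromatic number runs in time $O^*(2^{o(\mathrm{tw}\log\mathrm{tw})})$, even if treewidth is replaced by treedepth. For clique-width, the base must be exponential in $k$ for every constant ratio. To our knowledge, even a $2$-approximation in time $O^*(2^{O(\mathrm{tw})})$ had not been ruled out before.

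**Techniques.** Our graph is the game tree of a builder, who presents blocks of vertices one at a time and branches on a short summary of how each block was colored. In a coloring with $rk$ colors, almost every vertex lies in a color class that imitates one of the $k$ intended classes. Each such vertex reveals about $\log k$ bits of an encoded assignment.

Call a class heavy once it has revealed about $n/k$ bits. If the formula is unsatisfiable, no mutually consistent set of heavy classes can imitate almost all intended classes. This lets the builder design later blocks on which heavy classes are useless. The colors therefore run out after about $rn/\log k$ vertices. The floor appears because the builder can confine itself to intended classes that have at most $\lfloor r\rfloor$ imitators.

Several ingredients come from earlier work. Dvořák and Kawarabayashi [8] unfolded online coloring games into graphs of small treewidth. Decoding independent sets through intersecting families follows Dinur and Safra [7]. We search for an error in an assignment with the Karchmer–Wigderson game [13]. Like Barto and Kozik [2], we create the gap by a combinatorial argument, in our case a variant of patience sorting.

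## 2 Definitions and Preliminaries

We use the standard notions of treewidth, treedepth, and clique-width. Algorithms receive the relevant decomposition with the input, and logarithms are binary. We use one fact about clique-width: a graph obtained from a graph of pathwidth $p$ by replacing vertices with cliques of twins has clique-width at most $p+2$ [14, Lemma 1]. The expression can be computed from the path decomposition in polynomial time.

An *$r$-approximation* receives $G$ and $k$, accepts if $\chi(G)\le k$, and rejects if $\chi(G)>rk$. Lower bounds for this task also apply to finding a coloring and to approximating $\chi(G)$. The number $k$ is part of the input, so the degree of the polynomial hidden by $O^*$ does not depend on $k$.

We use two hypotheses. In both, $n$ is the number of variables of $\phi$.

* **Formula-SETH.** For no $\epsilon>0$ can the satisfiability of Boolean formulas be decided in time $(2-\epsilon)^n|\phi|^{O(1)}$. Hypotheses of this kind were proposed in [1]. This one follows from the same statement for CNF formulas of unbounded width [4], which remains open [19].
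* **SAT-ETH.** The satisfiability of CNF formulas of unbounded width cannot be decided in time $2^{o(n)}|\phi|^{O(1)}$. This follows from $\mathrm{FPT}\neq\mathrm{W}[1]$ ([20]; see [16, Theorem 3]).

As in [16, 20], $o(t)$ in a running time means $t/\iota(t)$ for a computable, nondecreasing, unbounded function $\iota$.

A formula is *layered* if its leaves are literals, all at the same depth, and the gates at each depth have the same type (AND or OR) and the same fan-in, a power of two. Let $D$ be the sum, over the OR levels, of the logarithm of the fan-in. By duplicating subformulas, a CNF formula can be made layered in polynomial time with $D=O(\log n)$. By Spira's balancing theorem [22], any formula can be made layered in polynomial time with $D=O(\log|\phi|)$.

We will compare an intended $k$-coloring with an arbitrary coloring that uses more colors. To keep them apart, we call the elements of $[k]$ *hues* and reserve the word *color* for the second coloring.

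## 3 Palette Systems

In this section we construct the set systems that force a color to imitate a single hue. Fix an integer $s$ and a real $\eta\in(0,1)$. A *palette* is a function $P:[k]\to[q]$, where $q\ge s$. Its *shadow* is $\bar P=P^{-1}([s])$.

**Definition 1.** Let $\mathcal P$ be a multiset of at least $k(k-1)$ palettes, and let $\sigma=|\mathcal P|/q$. We call $\mathcal P$ an *$(s,\eta)$-palette system* if the following hold.

* **(P1)** For uniformly random $P\in\mathcal P$, all hues $\alpha\ne\alpha'$, and all $a\in[s]$, we have $\Pr[P(\alpha)=a]=1/q$ and $\Pr[P(\alpha)=P(\alpha')=a]\le1/q^2$.
* **(P2)** If the palettes in $\mathcal A\subseteq\mathcal P$ have nonempty, pairwise intersecting shadows, then some hue lies in the shadow of all but at most $\eta\sigma$ of them.
* **(P3)** Let $\mathcal A,\mathcal A'\subseteq\mathcal P$ each have size at least $\eta\sigma$, and let $a,a'\in[s]$. Suppose that $P(\alpha)=a$ for all $P\in\mathcal A$ and $P'(\alpha')=a'$ for all $P'\in\mathcal A'$. Then some $P\in\mathcal A$ and $P'\in\mathcal A'$ satisfy $\bar P\cap\bar P'\subseteq\{\alpha\}\cap\{\alpha'\}$.

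Our first system has constant $q$, which the tight exponent requires. For this system, (P2) is a weak form of a theorem of Dinur and Friedgut [6]. We include a short proof by the spectral method of [11].

**Lemma 2.** For all $s,\eta$ there is a $q$ such that, for every $k\ge2$, the set of all functions $[k]\to[q]$ is an $(s,\eta)$-palette system.

*Proof.* Let $\rho=s/q$ and $\lambda=\rho/(1-\rho)$. We take $\rho$ sufficiently small in terms of $s$ and $\eta$. A random shadow $Z$ contains each hue independently with probability $\rho$. We expand functions of $Z$ in the orthonormal basis of products of the functions $\psi_\alpha=(1_{\alpha\in Z}-\rho)/\sqrt{\rho(1-\rho)}$.

Couple two random shadows $Z,Z'$, independently for each hue, so that they are always disjoint. Then $\mathbb E[\psi_\alpha(Z)\psi_\alpha(Z')]=-\lambda$. Let $f,f'$ be the indicators of two cross-intersecting families, meaning that every set of the first meets every set of the second. Then
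$$0=\mathbb E[f(Z)f'(Z')]=\sum_T(-\lambda)^{|T|}\hat f(T)\hat f'(T).\tag{1}$$
Separating the term $T=\emptyset$ and applying Cauchy–Schwarz gives
$$\mathbb Ef\cdot\mathbb Ef'\le\lambda^2.\tag{2}$$

For (P3), consider the sets $\bar P\setminus\{\alpha,\alpha'\}$ for those $P\in\mathcal A$ with $\bar P\cap\{\alpha,\alpha'\}=\{\alpha\}$. Conditioning on $P(\alpha)=a$ shows that they have measure at least $\eta-\rho$ on the ground set $[k]\setminus\{\alpha,\alpha'\}$. The same holds for $\mathcal A'$, with $\alpha$ and $\alpha'$ exchanged. Since $\eta-\rho>\lambda$, inequality (2) gives a disjoint pair of such sets. This proves (P3).

For (P2), let $f$ be the indicator of the family of shadows, and put $\mu=\mathbb Ef$ and $\zeta=\eta/s$. We need a hue such that the members avoiding it have measure at most $\zeta\rho$. We may assume $\mu>\zeta\rho$. By (2), $\mu\le\lambda$.

Let $w=\sum_\alpha\hat f(\{\alpha\})^2\le\mu$, and let $M$ be the largest term of this sum. Equation (1) gives $\mu^2\le\lambda w+\lambda^3\mu$, so $w\ge\zeta\mu/2$. Put $\Lambda=\sum_\alpha\hat f(\{\alpha\})\psi_\alpha$. Since $\mathbb E\psi_\alpha^4\le1/\rho$, Hölder's inequality gives
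$$w^4=(\mathbb E[f\Lambda])^4\le\mu^3\,\mathbb E\Lambda^4\le\mu^3(3w^2+wM/\rho).$$
Hence $M/\rho\ge\zeta^3/8-3\lambda\ge\zeta^3/9$.

Let $\alpha$ attain $M$. Let $\mu_1$ and $\mu_0$ be the means of $f$ given $\alpha\in Z$ and given $\alpha\notin Z$. We have $M=\rho(1-\rho)(\mu_1-\mu_0)^2$ and $\mu_0\le2\lambda$, so $\mu_1\ge\zeta^{3/2}/3$. The two restrictions of $f$ are cross-intersecting on $[k]\setminus\{\alpha\}$. By (2), $\mu_0\le3\lambda^2\zeta^{-3/2}\le\zeta\rho$. ∎

Our second system has polynomial size, which will allow $k$ to be a power of $n$.

**Lemma 3.** For all $s,\eta$ and every sufficiently large power of two $t$, there is an explicit $(s,\eta)$-palette system with $k=t^4$, $q=t^3$, and $|\mathcal P|=k(k-1)$.

*Proof.* Identify $[k]$ with the field $\mathbb F_k$ and fix a $t$-to-one map $\pi:\mathbb F_k\to[q]$. Take the palettes $\alpha\mapsto\pi(\beta_1\alpha+\beta_0)$ with $\beta_1\ne0$. Exactly one affine map sends a given pair of distinct elements to another given such pair. This gives (P1), and shows that any two distinct hues lie together in at most $(st)^2$ shadows. Each shadow has size $st$. For large $t$ we have $\eta\sigma=\eta t(t^4-1)>(st)^4$.

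For (P2), suppose that no hue lies in all shadows of $\mathcal A$. Fix $P_0\in\mathcal A$, and for each $\alpha\in\bar P_0$ fix a shadow of $\mathcal A$ that avoids $\alpha$. Every shadow of $\mathcal A$ contains some $\alpha\in\bar P_0$ and also an element of the shadow fixed for $\alpha$. There are at most $(st)^2$ such pairs, so $|\mathcal A|\le(st)^4<\eta\sigma$.

For (P3), choose $P\in\mathcal A$, with $\alpha'\notin\bar P$ if $\alpha'\ne\alpha$. Then choose $P'\in\mathcal A'$ whose shadow avoids $\bar P\setminus\{\alpha'\}$. These requirements exclude at most $(st)^2$ and $(st)^3$ palettes, respectively. ∎

## 4 Lower Bound for Treewidth

**Theorem 4.** Let $r\ge1$ be real and let $\epsilon>0$. If $k$-Coloring has an $r$-approximation running in time $f(k)\,k^{(1/\lfloor r\rfloor-\epsilon)\mathrm{tw}}|G|^{O(1)}$ for some function $f$, then the Formula-SETH is false.

We present the reduction for an arbitrary palette system, so that it can be reused in Section 5.

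### 4.1 Parameters and Basic Gadgets

By increasing $r$ slightly without changing $\lfloor r\rfloor$, we may assume that $r$ is rational. Fix a rational $\gamma\in(0,1/100]$ and define
$$j=\lfloor r\rfloor,\qquad\delta=1-\frac r{j+1},\qquad R=\lceil2r/\delta\rceil,\qquad s=R^2,\qquad\eta=\frac{\gamma^2}{24sR}.$$
Fix also an integer $B\ge\max\{4s,(3e^2j)^{1/\gamma}\}$. Constants hidden by $O(\cdot)$ in the reduction depend only on $r$ and $\gamma$.

The reduction receives a layered formula $\phi$ on $n$ variables, an $(s,\eta)$-palette system $\mathcal P$, and a number $L=B^h$ with $h\ge1$ an integer. For a sufficiently large constant $C_0=C_0(r,\gamma)$, we require
$$L\le\frac{k}{C_0q}\qquad\text{and}\qquad n\ge C_0|\mathcal P|^4(D+\log n).\tag{3}$$
We split the variables into $h$ *chunks* of $n'=\lceil n/h\rceil$ bits, adding dummy variables if needed. The remaining parameters are as follows.

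| Parameter | Role |
|---|---|
| $\ell=\lfloor rk\rfloor$ | number of colors |
| $\kappa=\lceil\delta k\rceil$ | number of hues in use at one time |
| $g=\lfloor\gamma\kappa/(2qL)\rfloor$ and $K=gL$ | sizes of a module and of a clique |
| $b=K\lvert\mathcal P\rvert$ | maximum size of a block |
| $A=\lceil n'/((1-\gamma)\log B)\rceil$ | number of vertices that determine an assignment |
| $\theta=(1+\gamma)A/((1-\gamma)\kappa)$ | threshold for a heavy color |
| $N=\lfloor3jA/b\rfloor$ | maximum number of blocks in a phase |
| $E=\lfloor\gamma^2A/(4b)\rfloor$ | maximum number of blocks in an epoch |

By (3), we have $g\ge1$ and $n/\log L\le A\le(1+2\gamma)n/\log L$. Also $\gamma\kappa/(4q)\le K\le\gamma\kappa/(2q)$. Since $\sigma=b/(Kq)$, we obtain
$$\ell\le\frac{R\kappa}2,\qquad\sigma\le\frac{4b}{\gamma\kappa},\qquad\ell\eta\sigma\le\frac{\gamma b}{12s},\qquad E\sigma\le\gamma\theta.\tag{4}$$

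**Networks.** Identify $[L]$ with $[B]^h$. A *network* is a butterfly network with $h$ layers. Layer $u$ has one *switch* for each value of the $h-1$ coordinates other than $u$. A setting gives each switch a permutation of $[B]$, and layer $u$ moves a point by applying the permutation of its switch to coordinate $u$. Applying layers $1,\dots,h$ in order computes a permutation of $[L]$. We view the setting of a layer as a set of *entries*, which are triples (switch, input digit, output digit).

If the network sends $y$ to $y'$, then the point entering layer $u$ is $(y'_1,\dots,y'_{u-1},y_u,\dots,y_h)$. So the pair $(y,y')$ alone determines one entry of each layer that the setting must contain. We say that $(y,y')$ *requires* these entries. Under a fixed setting, distinct inputs use distinct entries in every layer.

**The code.** We use $g$ networks for each palette and each of $N$ positions. A *word* is a setting of one layer in all these networks. It consists of $Nb$ entries, and the same set of words serves every layer.

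**Lemma 5.** In time $2^{O(A)}$ one can compute words $\mathrm{Enc}(z)$, for $z\in\{0,1\}^{n'}$, such that any two share fewer than $A$ entries.

*Proof.* A random permutation of $[B]$ agrees with a fixed one on $i$ given points with probability $(B-i)!/B!\le(e/B)^i$. So a random word shares at least $A$ entries with a fixed word with probability at most
$$\binom{Nb}{A}(e/B)^A\le(3e^2j/B)^A\le B^{-(1-\gamma)A}\le2^{-n'}.$$
We can therefore choose the words greedily among all $2^{O(A)}$ candidates. ∎

**Blocks.** A block is specified by at most $s$ *options*, numbered by distinct elements of $[s]$, and a set $I_a$ of at least $\gamma\kappa$ hues for each option $a$. Call a palette $P$ *good* if $|P^{-1}(a)\cap I_a|\ge K$ for every option $a$. For each good palette $P$ we do the following.

1. We create a clique on the vertex set $[g]\times[L]$. The sets $[g]\times\{y\}$ are its *modules*.
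2. For each option $a$, we fix a set $Q_P(a)\subseteq P^{-1}(a)\cap I_a$ of size $K$ and index its elements by $[g]\times[L]$.
3. We give every vertex of the clique the *support* $\{(a,\alpha):a\text{ is an option and }\alpha\in Q_P(a)\}$.

By (P1), the number $|P^{-1}(a)\cap I_a|$ has mean at least $2K$ and variance at most its mean. By Chebyshev's inequality, the fraction of palettes that are not good is at most $2s/K\le1/2$. So every block has between $b/2$ and $b$ vertices.

Each block will have a position in $[N]$, and it uses the networks of that position. A *state* of the block is an option $a$ together with a setting of all its networks. A state gives distinct hues to the vertices of each clique: the hue of $Q_P(a)$ with index $(i,y)$ goes to the vertex $(i,y')$, where the $i$-th network of $P$ sends $y$ to $y'$.

Let $(a,\alpha)$ be in the support of a vertex $v$ in the clique of $P$. We read the triple $(v,a,\alpha)$ as the assertion that the option is $a$ and that hue $\alpha$ goes to the module of $v$. Suppose that $\alpha$ has index $(i,y)$ in $Q_P(a)$ and that $v$ lies in module $y'$. Then the triple *requires* the entries that $(y,y')$ requires in the $i$-th network of $P$.

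### 4.2 A Protocol for Finding False Assertions

The following protocol refers to a list of blocks with distinct positions, called the *old* blocks. Informally, Alice says that she knows a satisfying assignment. Bob knows a coloring, and makes her contradict many of its assertions.

Let $\tau=\gamma b/(6j)$. The protocol has $\lceil1/\eta\rceil$ rounds, each with three steps.

1. The players walk from the output of $\phi$ to a literal. Bob chooses the input at AND gates and Alice chooses it at OR gates. Let $u$ be the chunk that contains the variable of this literal.
2. Bob either passes, or sends a set $Y$ of entries and an integer $m_X\in\{0,\dots,b\}$ for each old block $X$. Such a message is *legal* only if
$$|\mathrm{Enc}(z)\cap Y|\le\sum_Xm_X-\gamma A/2$$
for every value $z$ of chunk $u$ that makes the literal true.
3. If Bob did not pass, Alice names an old block $X$ and a state of $X$ whose layer $u$ contains at most $m_X-\tau$ entries of $Y$.

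Alice always has an answer to a legal message. Take any $z$ that makes the literal true. Since $\tau\le\gamma A/(2N)$, averaging shows that the restriction of $\mathrm{Enc}(z)$ to some old block $X$ contains at most $m_X-\tau$ entries of $Y$.

We pad all messages to lengths fixed in advance. In step 3, an invalid bit string is read as the first valid answer, and after a pass the bits are ignored. Alice thus sends exactly
$$\Delta=O(D+\log n+b\log k)$$
bits, and every string of this length is allowed. Bob sends $O(A+\log|\phi|)$ bits.

A strategy for Bob specifies a *reply* to each string $\nu$ of fewer than $\Delta$ bits. The reply is what he sends after Alice has sent $\nu$ and before her next bit, and it may be empty. A run *denies* a triple $(v,a,\alpha)$ if in that run Alice sends a state of the block of $v$ in which the triple is false.

Since $b\log k\le|\mathcal P|^2$, condition (3) gives $A/b\ge C_0|\mathcal P|^2(D+\log n)$. By choosing $C_0$ large, we may therefore assume that $E$ exceeds any prescribed constant multiple of $\Delta$.

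### 4.3 Construction

We describe a deterministic *builder* that creates blocks one at a time. At certain moments it asks for a legal reply of Bob, and after each block it receives a *report*. A report lists some colors in $[\ell]$. For each listed color it gives a *center* $(a,\alpha)$, consisting of an option of the block and a hue, and a number of *claims* between $1$ and $\sigma$. For now, these are only formal data.

The *hue of a color* is the hue in its first reported center. The block of that report is the *witness* of the color. Blocks are grouped into stages, stages into epochs, and epochs into phases.

**Phases.** At the start of a phase, the builder chooses a set $I$ of $\kappa$ hues, each of which is the hue of at most $j$ colors. This is possible because at most $\ell/(j+1)\le(1-\delta)k$ hues belong to more than $j$ colors. The phase ends as soon as at least $\gamma\kappa$ colors have acquired their hue during it.

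The builder **halts** as soon as the current phase has more than $(1+10\gamma)jA$ vertices. A phase therefore has at most $N$ blocks, and we give them positions $1,2,\dots$ in order.

**Epochs.** An epoch ends after $E$ blocks, or when its phase ends. Its old blocks are the blocks of the phase that precede the epoch. A color is *heavy* during the epoch if at least $\theta$ claims were reported for it in the old blocks.

Each epoch has its own instance of the protocol. It also has *registers* $1,\dots,R$, which are initially empty and have *level* $0$. Register $0$ is always empty. Registers store *tokens*, each consisting of a bit string and a set of colors. At the start of the epoch, the builder asks for Bob's reply to the empty string.

**Stages.** Let $S$ consist of the empty string and the strings of all tokens currently in the registers. For $\xi\in\{0,1\}^\Delta$, let $\mathrm{opt}(\xi)$ be the prefix of $\xi$ that is one bit longer than its longest prefix in $S$. The options of each block in the stage are the values of $\mathrm{opt}$. The *cell* of an option $a$ is $\mathrm{opt}^{-1}(a)$.

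For each option $a$, let $U_a$ be the set of heavy colors that have been reported with option $a$ so far in this stage. The next block is created with
$$I_a=I\setminus\{\text{hues of the colors in }U_a\}.$$
The stage ends when its epoch ends, or when the colors of some $U_a$ have more than $(1-\gamma)\kappa$ distinct hues. Thus $|I_a|\ge\gamma\kappa$ whenever a block is created.

If the stage ends and the epoch continues, the builder takes one such option $a$ and processes the token $(a,U_a)$ as follows.

1. It finds the smallest $i\ge1$ such that register $i$ has level less than the length $|a|$.
2. If $i=R$ or $|a|=\Delta$, it **halts**.
3. Otherwise, it overwrites register $i$ with the tokens of register $i-1$ and the new token, and sets the level of register $i$ to $|a|$.
4. It asks for Bob's reply to $a$, unless this reply is already known.

Register $R$ stays empty, so step 1 is well defined. A nonempty register $i$ holds $i$ tokens, whose strings are at least as long as its level. There are therefore at most $2|S|\le2+R(R-1)\le s$ options. The strings with known replies form a prefix-closed set that contains $S$.

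Every update strictly increases the level of a register. So an epoch has at most $R$ tokens of each length and at most $R\Delta+1$ stages. There are at most $\ell/(\gamma\kappa)+1=O(1)$ phases, each with at most $N/E+1=O(1)$ epochs. In particular, the builder always halts. By the choice of $C_0$, a phase has at most $E$ stages.

**The graph.** We run the builder on all possible sequences of reports and legal replies. This gives a tree of executions. The graph $G(\phi)$ has one block for each node of this tree at which a block is created.

The *memory* of a block consists of the earlier blocks of its phase and all earlier witnesses, on its own branch. Options of two blocks on one branch, or of the same block, are *compatible* if the blocks lie in different epochs or the two cells intersect. An option of length $\Delta$, together with the known replies, is a complete run of the protocol, and it denies the triples that this run denies. Shorter options deny nothing.

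Let $X'$ be a block, and let $X$ be either $X'$ or a block in its memory. Let $v\in X$ and $v'\in X'$ lie in different cliques. We join $v$ and $v'$ **unless** there are a hue $\alpha$ and options $a,a'$ such that:

* $(a,\alpha)$ is in the support of $v$ and $(a',\alpha)$ is in the support of $v'$;
* $a$ and $a'$ are compatible; and
* $a'$ does not deny $(v,a,\alpha)$.

The third condition is automatic when $X=X'$. Apart from the cliques, there are no other edges.

### 4.4 Correctness and Width

**Lemma 6.** If $\phi$ is satisfiable, then $G(\phi)$ is $k$-colorable.

*Proof.* Let $x=(x_1,\dots,x_h)$ be a satisfying assignment, split into chunks. We define a state for each block, going down the tree. Layer $u$ is set according to $\mathrm{Enc}(x_u)$. It remains to choose the option.

The old blocks of the current epoch already have their states. Let Alice play as follows. At an OR gate she takes the first input that is true under $x$, so the walk ends at a true literal. In step 3 she names the first old block whose state is a valid answer, and sends that state. Such a block exists by the averaging argument in Section 4.2, applied to $z=x_u$.

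Extend the known replies to any legal strategy for Bob, and let $\xi$ be the string that Alice sends against it. We choose the option $\mathrm{opt}(\xi)$. It does not depend on the extension, because the replies to all strings in $S$ and to their prefixes are known.

Give each vertex its hue under these states. The cliques are properly colored. Suppose that $v\in X$ and $v'\in X'$, as in the edge rule, receive the same hue $\alpha$. Let $a$ and $a'$ be the chosen options of $X$ and $X'$. The support condition holds by construction. If the blocks lie in one epoch, an extension of the replies known at $X'$ also extends those known at $X$, so its string $\xi$ lies in both cells. Finally, if $|a'|=\Delta$, then $a'=\xi$. In this run Alice sends only the chosen states, so she does not deny $(v,a,\alpha)$. Hence $v$ and $v'$ are not adjacent. ∎

For the converse, suppose that $\phi$ is unsatisfiable and that $G(\phi)$ has a proper coloring with $\ell$ colors. We fix this coloring until we reach a contradiction in Lemma 10.

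Call $(a,\alpha)$ a *center* of color $c$ in block $X$ if at least $\eta\sigma$ vertices of $X$ have color $c$ and have $(a,\alpha)$ in their support. For each such vertex $v$, the triple $(v,a,\alpha)$ is a *claim* of $c$.

**Lemma 7.** Let $X$ be either $X'$ or a block in its memory. Suppose that $c$ has center $(a,\alpha)$ in $X$ and center $(a',\alpha')$ in $X'$. Then $\alpha=\alpha'$, the options $a$ and $a'$ are compatible, and $a'$ denies fewer than $\eta\sigma$ of the claims $(v,a,\alpha)$ of $c$ in $X$.

*Proof.* Take any set of at least $\eta\sigma$ of these claims, and all claims $(v',a',\alpha')$ of $c$ in $X'$. A color occurs at most once in a clique, so (P3) applies to their palettes. It gives vertices $v,v'$ whose palettes satisfy $\bar P\cap\bar P'\subseteq\{\alpha\}\cap\{\alpha'\}$. These vertices lie in different cliques, since the shadow of a good palette has at least $K\ge2$ elements.

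The two vertices have the same color, so they are not adjacent. The hue in the edge rule lies in both shadows, and hence equals both $\alpha$ and $\alpha'$. The options in the edge rule must then be $P(\alpha)=a$ and $P'(\alpha)=a'$. So these options are compatible, and some claim in the chosen set is not denied. ∎

Distinct options of one block have disjoint cells. By Lemma 7, a color therefore has at most one center in a block. By (P1), it has at most $\sigma$ claims there.

**Lemma 8.** In every block $X$, at least $(1-\gamma)|X|$ vertices carry a claim.

*Proof.* Fix a color $c$. The palettes whose cliques contain $c$ have pairwise intersecting shadows. Let $\alpha$ be the hue given by (P2). Apart from at most $\eta\sigma$ exceptions, these palettes satisfy $P(\alpha)=a$ for some $a\in[s]$. Fix such an $a$.

Fewer than $\eta\sigma$ of the corresponding vertices lack $(a,\alpha)$ in their support. Otherwise (P3) would give two of them whose supports have no hue in common, and these would be adjacent. The vertices that do have $(a,\alpha)$ in their support either all carry claims or number fewer than $\eta\sigma$.

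Summing over all colors and using (4), at most $(2s+1)\ell\eta\sigma\le\gamma b/2\le\gamma|X|$ vertices carry no claim. ∎

We now follow the branch of the tree on which every report lists the true centers and numbers of claims. Witnesses never leave the memory. So, by Lemma 7, all centers of a color on this branch have the same hue.

In each epoch of this branch, Bob's replies follow the strategy of the next lemma. We say that a run *accuses* a color if it denies at least $\eta\sigma$ of its claims in a single old block.

**Lemma 9.** In each epoch, Bob has a legal strategy such that, whatever Alice sends, the heavy colors that remain unaccused have at most $(1-\gamma)\kappa$ distinct hues.

*Proof.* At the start of a round, let $F$ be a largest set of unaccused heavy colors with pairwise distinct hues. If $|F|\le(1-\gamma)\kappa$, Bob has reached his goal. He walks arbitrarily and passes.

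Otherwise, let $m_X$ be the number of claims of colors of $F$ in the old block $X$. Then
$$m:=\sum_Xm_X\ge(1-\gamma)\kappa\theta=(1+\gamma)A.$$
Let $Y_u$ be the set of entries of layer $u$ that these claims require, so $|Y_u|\le m$. At most one value $z$ satisfies $|\mathrm{Enc}(z)\cap Y_u|>m-\gamma A/2$, since two such words would share more than $m-\gamma A\ge A$ entries. Let $x_u^*$ be this value if it exists, and an arbitrary value otherwise.

The assignment $x^*=(x_1^*,\dots,x_h^*)$ does not satisfy $\phi$. At AND gates, Bob chooses inputs that are false under $x^*$. The walk then ends at a literal that is false under $x^*$, say in chunk $u$. Bob sends $Y_u$ and the numbers $m_X$. This is legal, because every value that makes the literal true differs from $x_u^*$.

Alice answers with a block $X$ and a state. Consider the claims of $F$ in $X$ that are true in this state. Two of them in the same clique have different colors, and hence different hues. They therefore require distinct entries of layer $u$, all of which lie in $Y_u$ and in Alice's state. So there are at most $m_X-\tau$ of them, and at least $\tau$ claims of $F$ in $X$ are denied.

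By (4) and $j\le s$, we have $\tau\ge2\ell\eta\sigma$. The colors that remain unaccused account for at most $\ell\eta\sigma$ of the denied claims. Each other color accounts for at most $\sigma$. So the round accuses at least $\eta\ell$ new colors. After $\lceil1/\eta\rceil$ rounds, either Bob has passed or no color remains unaccused. ∎

**Lemma 10.** If $\phi$ is unsatisfiable, then $\chi(G(\phi))>rk$.

*Proof.* The builder halts on every branch. We show that none of the three halting conditions can occur on the branch defined by the supposed coloring.

*No token has length $\Delta$.* Suppose that $(a,U_a)$ is such a token. Then $a$ is a complete run against Bob's strategy. The colors in $U_a$ are heavy and have more than $(1-\gamma)\kappa$ distinct hues. By Lemma 9, the run accuses some $c\in U_a$. But $c$ has a center with option $a$ in a block whose memory contains all old blocks. This contradicts Lemma 7.

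*Step 1 never selects register $R$.* We show that if a token $(a,U_a)$ selects register $i$, then $U_a$ is disjoint from the set $U$ of every token $(\nu,U)$ in register $i-1$. By the choice of $i$, we have $|\nu|\ge|a|$. In the stage that produced $(\nu,U)$, the cell of $\nu$ consisted of extensions of $\nu$. In the current stage $\nu\in S$, so every extension $\xi$ of $\nu$ has $|\mathrm{opt}(\xi)|>|\nu|\ge|a|$. The two cells are therefore disjoint, and Lemma 7 gives $U\cap U_a=\emptyset$.

By induction, the tokens in each register have pairwise disjoint color sets. Selecting register $R$ would give $R$ disjoint sets, each with more than $(1-\gamma)\kappa$ colors. This contradicts $\ell\le R\kappa/2$.

*No phase is too large.* A heavy color has claims in at most one block of each stage. Indeed, once it has a center $(a,\alpha)$, Lemma 7 forces every later center in that stage to be $(a,\alpha)$ too. But $\alpha$ is no longer in $I_a$, so this pair lies in no later support of the stage.

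Now fix a phase and a color, and consider the last epoch of the phase in which the color is not heavy. Within the phase, the color has fewer than $\theta$ claims before this epoch and at most $E\sigma$ claims during it. Afterwards it has at most $\sigma$ claims in each of at most $E$ stages. By (4), it has at most $(1+2\gamma)\theta$ claims in the phase.

Set aside the last block of the phase. Every color with a claim in the other blocks has its hue in $I$. At most $j\kappa$ such colors had a hue when the phase began, and fewer than $\gamma\kappa$ acquired one in these blocks. By Lemma 8, the number of vertices in the phase is at most
$$\frac{(j+\gamma)\kappa(1+2\gamma)\theta}{1-\gamma}+b\le\frac{(1+\gamma)^2(1+2\gamma)}{(1-\gamma)^2}\,jA+b\le(1+8\gamma)jA.$$
Here we used $b\le\gamma A$, which follows from $E\ge1$. The bound is below the halting threshold. ∎

**Lemma 11.** The graph $G(\phi)$ can be constructed in time $2^{O(n/\log L)}|\phi|^{O(1)}$, together with:

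1. a tree decomposition of width at most $(1+14\gamma)jn/\log L$;
2. an elimination forest of depth $O(n/\log L)$;
3. a clique-width expression with $O(qLn/k)$ labels.

*Proof.* A report takes $O(k\log b)=O(b)$ bits, because $b\ge k^2$. A branch has $O(N)$ blocks, so its reports take $O(A)$ bits. In each of its $O(1)$ epochs, the builder asks for replies to at most $R$ strings of each length. These replies are together at most $R$ times as long as Bob's part of one run. A branch is therefore described by $O(A+\log|\phi|)$ bits. The code, legality, compatibility, and denial can all be computed by exhaustive search in time $2^{O(A)}|\phi|^{O(1)}$. This proves the time bound.

For the tree decomposition, give each block a bag consisting of the block and its memory, and arrange the bags as in the execution tree. A block that leaves the memory never returns, so this is a valid decomposition. There are at most $\ell$ witnesses. By (3), each bag has size at most
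$$(1+10\gamma)jA+(\ell+1)b\le(1+14\gamma)jn/\log L.$$

Every edge joins two vertices on a common branch, and a branch has $O(A)$ vertices. This gives the elimination forest.

Finally, the vertices of a module are true twins. Keeping one vertex from each module leaves a graph of treedepth, and hence pathwidth, $O(A/g)=O(qLn/k)$. The fact quoted in Section 2 gives the expression. ∎

*Proof of Theorem 4.* We may assume $\epsilon<1/j$. Let $d\ge1$ be the degree of the polynomial in the supposed algorithm. Choose $\gamma\le\epsilon/28$, so that $(1-j\epsilon)(1+14\gamma)\le1-\epsilon/2$.

Use the palette system of Lemma 2, whose $q$ does not depend on $k$. Let $L$ be the largest power of $B$ allowed by (3). Then $\log L=\log k-O(1)$. By Lemmata 6, 10, and 11, running the algorithm on $G(\phi)$ decides $\phi$ in time $f(k)\,2^{\beta n}|\phi|^{O(d)}$, where
$$\beta=\frac{(1-\epsilon/2)\log k+O(d)}{\log k-O(1)}.$$
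Fix $k$ large enough that $\beta\le1-\epsilon/4$.

It remains to handle formulas that violate the second condition of (3). As $k$ is now fixed and $D=O(\log|\phi|)$, the number of variables of such a formula is at most a constant times $\log|\phi|$. Exhaustive search decides it in polynomial time. ∎

## 5 Chromatic Number, Clique-Width, and the SAT-ETH

We now use the same construction with other parameters. Its input is a CNF formula, so $D=O(\log n)$, and we fix $\gamma=1/100$.

**Theorem 12.** Let $r\ge1$ be any constant. Suppose that Coloring has an $r$-approximation with one of the following running times:

1. $2^{o(w\log w)}|G|^{O(1)}$, where $w$ is the treewidth or even the treedepth;
2. $2^{o(k)\cdot\mathrm{cw}}|G|^{O(1)}$.

Then the SAT-ETH is false, and hence $\mathrm{FPT}=\mathrm{W}[1]$.

*Proof.* For the first statement, use Lemma 3 with $t=\Theta(n^{1/40})$. Then $|\mathcal P|^4\le t^{32}=O(n^{4/5})$. For large $n$, condition (3) therefore holds with some $L=\Theta(t)$. By Lemma 11, the graph has treewidth and treedepth $O(n/\log n)$, and it is constructed in time $2^{O(n/\log n)}|\phi|^{O(1)}$. The supposed algorithm then decides $\phi$ in time $2^{o(n)}|\phi|^{O(1)}$.

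For the second statement, write the running time as $2^{k\cdot\mathrm{cw}/\iota(k)}|G|^{O(1)}$ and use Lemma 2. Given $h$, put $L=B^h$ and choose $k\ge C_0qL$ with $\iota(k)\ge hL$. Condition (3) holds for all $n$ above a computable function of $h$. Since $q$ is constant, Lemma 11 gives $k\cdot\mathrm{cw}=O(Ln)$. So we decide $\phi$ in time $2^{O(n/h)}|\phi|^{O(1)}$, with constants independent of $h$. Letting $h$ grow sufficiently slowly with $n$ gives time $2^{o(n)}|\phi|^{O(1)}$. ∎

## 6 Algorithms

The bounds of Theorem 12 are matched by the exact algorithms recalled in the introduction. Theorem 4 is matched by the following algorithm. It rests on the vertex partition of Ding, Oporowski, Sanders, and Vertigan [5], and we include it for completeness.

**Theorem 13.** For every real $r\ge1$, $k$-Coloring has an $r$-approximation running in time $O^*(k^{\mathrm{tw}/\lfloor r\rfloor})$.

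*Proof.* Let $j=\lfloor r\rfloor$. We may assume $k\le|V(G)|$. Traverse the tree decomposition from the root, and number the vertices greedily with $0,\dots,\mathrm{tw}$ so that the vertices of each bag receive distinct numbers. Partition the vertices by their number modulo $j$.

Each part has at most $\mathrm{tw}/j+1$ vertices in every bag. Dynamic programming therefore decides whether it is $k$-colorable in time $O^*(k^{\mathrm{tw}/j})$. If some part is not $k$-colorable, then neither is $G$. Otherwise, disjoint sets of colors for the parts give a coloring of $G$ with $jk\le rk$ colors. ∎

## 7 Conclusions – Open Problems

We have determined the exponent of approximate $k$-Coloring on treewidth for every constant ratio. For clique-width, we have shown that no constant ratio allows a base subexponential in $k$.

Our bounds are asymptotic in $k$ and leave a factor $k^{o(1)}$ in the base for treewidth. In particular, they do not decide whether one extra color allows time $O^*((k-\epsilon)^{\mathrm{tw}})$ for a fixed $k$. For clique-width, it remains to find how the constant in $2^{\Theta(k\cdot\mathrm{cw})}$ depends on $r$. Our tight bound also uses the branching of the tree decomposition, and we do not know whether pathwidth has the same staircase. Finally, the algorithm of Theorem 13 achieves ratio $O(\log\mathrm{tw})$ in single-exponential time, while Theorem 12 excludes a constant ratio. What is the best ratio achievable in that time?

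## References

1. A. Abboud, T. D. Hansen, V. Vassilevska Williams, R. Williams. Simulating branching programs with edit distance and friends. STOC 2016.
2. L. Barto, M. Kozik. Combinatorial gap theorem and reductions between promise CSPs. SODA 2022.
3. A. Björklund, T. Husfeldt, M. Koivisto. Set partitioning via inclusion-exclusion. *SIAM J. Comput.*, 2009.
4. M. Cygan et al. On problems as hard as CNF-SAT. *ACM Trans. Algorithms*, 2016.
5. G. Ding, B. Oporowski, D. P. Sanders, D. Vertigan. Partitioning graphs of bounded tree-width. *Combinatorica*, 1998.
6. I. Dinur, E. Friedgut. Intersecting families are essentially contained in juntas. *Combin. Probab. Comput.*, 2009.
7. I. Dinur, S. Safra. On the hardness of approximating minimum vertex cover. *Ann. of Math.*, 2005.
8. Z. Dvořák, K. Kawarabayashi. Triangle-free graphs of tree-width $t$ are $\lceil(t+3)/2\rceil$-colorable. *European J. Combin.*, 2017.
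9. B. C. Esmer, J. Focke, D. Marx, P. Rzążewski. Fundamental problems on bounded-treewidth graphs: the real source of hardness. arXiv:2402.07331.
10. Y. Fei, D. Minzer, S. Wang. On the hardness of 4-to-1 games with perfect completeness. arXiv:2610.12378.
11. E. Friedgut. On the measure of intersecting families, uniqueness and stability. *Combinatorica*, 2008.
12. S. Huang. Improved hardness of approximating chromatic number. arXiv:1301.5216.
13. M. Karchmer, A. Wigderson. Monotone circuits for connectivity require super-logarithmic depth. *SIAM J. Discrete Math.*, 1990.
14. M. Lampis. Finer tight bounds for coloring on clique-width. ICALP 2018; arXiv:1804.07975.
15. M. Lampis. The primal pathwidth SETH. arXiv:2403.07239.
16. M. Lampis, M. Vasilakis. The primal pathwidth ETH. arXiv:2612.30809.
17. D. Lokshtanov, D. Marx, S. Saurabh. Known algorithms on graphs of bounded treewidth are probably optimal. SODA 2011.
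18. D. Lokshtanov, D. Marx, S. Saurabh. Slightly superexponential parameterized problems. *SIAM J. Comput.*, 2018.
19. MIT Hardness Group, J. Brunner, E. D. Demaine, F. Frei, T. Gomez, M. Hecher, J. Li, J. Lynch. ETH is dead, long live SH. arXiv:2611.02650.
20. H. Molter. Running-time lower bounds under FPT ≠ W[1]. arXiv:2611.26080.
21. OpenAI. Hardness of finding large independent sets in three-colorable graphs. Preprint, 2026.
22. P. M. Spira. On time-hardware complexity tradeoffs for Boolean functions. Hawaii International Conference on System Sciences, 1971.
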